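\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{coroll}[teo]{Corollary}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ll}{\mathcal L}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\title{Smooth foliations, rigidity and sharp stability\\ for singular nonlocal minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We first show that every $s$-minimal set, singular or not, satisfies a sharp quadratic stability
inequality whose constant depends only on $n$ and $s$.

We then prove that the two sides of any $s$-minimal cone, whatever its singular set,
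are foliated by smooth entire $s$-minimal surfaces.
If the cone is smooth away from its vertex, these leaves are the only solutions of the nonlocal
minimal surface equation lying on one side of it. This last statement needs no minimality,
stability or energy bound, and its analogue for classical minimal surfaces is false.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

The purpose of this paper is to describe what happens around a singular minimizer of the
fractional perimeter, and in particular to approximate singular minimizing cones by smooth minimizers.

Our starting point is \cite{Lom}. There, sets of locally finite $s$-perimeter are approximated
by smooth sets, and existence and compactness are established for local minimizers.
The approximating sets are level sets of mollifications, so they need not be minimal even if the
limit is. Whether they can be chosen minimal is a question about singular points, and such points are now
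known to occur. The Simons cone in $\R^8$ is $s$-minimal, by \cite{NP} for $s$ close to $1$ and by
\cite{DW} for every $s$. One of the Lawson cones of \cite{DDW} is $s$-minimal in $\R^7$ for small $s$,
by \cite{Pal}.

These results rest on explicit barriers adapted to the symmetries of one cone.
Our arguments use no symmetry, and apply in every dimension $n\geq2$ and for every $s\in(0,1)$.
We prove that:
\begin{itemize}
\item every $s$-minimal cone is a leaf of a foliation whose other leaves are smooth and $s$-minimal;
\item if the cone is smooth away from the vertex, every solution of the equation on one side of it is a leaf;
\item around any $s$-minimal set, the excess of $s$-perimeter controls the square of the $L^1$ distance.
\end{itemize}

We do not determine the smallest dimension in which singular $s$-minimal cones exist, which remains
the main open problem of the theory. We also leave open the uniqueness of the foliation for cones with
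non-isolated singularities.

\subsection{Nonlocal minimal surfaces}

For disjoint sets $A,B\subset\R^n$, an open set $\Omega$ and a set $E$, let
\[
\Ll_s(A,B):=\int_A\int_B\frac{dx\,dy}{|x-y|^{n+s}},\qquad
P_s(E,\Omega):=\frac12\int_{\R^{2n}\setminus(\Omega^c)^2}\frac{|\chi_E(x)-\chi_E(y)|}{|x-y|^{n+s}}\,dx\,dy.
\]
As in \cite{CRS,Lom}, $E$ is \emph{$s$-minimal in $\Omega$} if $P_s(E,\Omega)<\infty$ and
$P_s(E,\Omega)\leq P_s(F,\Omega)$ whenever $F\setminus\Omega=E\setminus\Omega$.
An \emph{entire minimizer} is a set which is $s$-minimal in every ball. An \emph{$s$-minimal cone} is an
entire minimizer $K\neq\emptyset,\R^n$ with $\lambda K=K$ for all $\lambda>0$.

The nonlocal mean curvature of $F$ at $y\in\partial F$ is
\[
H_s[F](y):=\lim_{\eps\to0^+}\int_{|z-y|>\eps}\frac{\chi_{F^c}(z)-\chi_F(z)}{|z-y|^{n+s}}\,dz.
\]
The limit exists in $[-\infty,\infty]$ if $F$ has an interior or exterior tangent ball at $y$.

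\begin{defin}
An open set $F\subset\R^n$ with $|\partial F|=0$ is a \emph{solution} if $H_s[F]\geq0$ at each boundary point
with an interior tangent ball, and $H_s[F]\leq0$ at each boundary point with an exterior tangent ball.
\end{defin}

Entire minimizers are solutions (\cite[Theorem 5.1]{CRS}). So is every open set with $C^2$ boundary and
vanishing nonlocal mean curvature.

\subsection{Foliations by smooth $s$-minimal sets}

\begin{teo}\label{fol_teo}
Let $K\subset\R^n$ be an $s$-minimal cone. There exists a continuous function $p:\R^n\to\R$, positively
homogeneous of degree one, such that the sets $E_t:=\{p<t\}$ satisfy:
\begin{enumerate}
\item[(i)] $E_0=K$, and $E_t$ is an entire minimizer with $\partial E_t=\{p=t\}$, for every $t\in\R$;
\item[(ii)] $p$ is $C^\infty$ in $\R^n\setminus\partial K$, so that $\partial E_t$ is a smooth radial graph for every $t\neq0$.
\end{enumerate}
In particular $K$ is the limit, from inside and from outside, of entire minimizers with smooth boundary.
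\end{teo}

For the classical perimeter this is due to Hardt and Simon \cite{HS} when $\partial K$ is smooth away from
the origin, and to Wang \cite{Wang} in general. In the fractional setting, a family of minimal hypersurfaces
asymptotic to the Simons cone is used in \cite{DW2}, for $s$ close to $1$.

As in \cite{HS,Wang}, we obtain a leaf by blowing up a one-sided perturbation of $K$.
Our perturbation is a forcing term $\tau|x|^{-s}$. It scales like the $s$-perimeter, and this makes the
minimizers star-shaped. To prove smoothness, we show that the distance between two ordered minimizers
is at least linear in the volume between them, also at singular points (Proposition \ref{sep_prop}).
Applied to a leaf and its dilations, this estimate shows that the leaf is Lipschitz.

\subsection{Solutions on one side of a cone}

\begin{teo}\label{rig_teo}
Let $K$ be an $s$-minimal cone such that $\partial K\setminus\{0\}$ is smooth, and let $E_t$ be as in
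Theorem \ref{fol_teo}. If $F$ is a solution and $K\subset F$, then either $F=\R^n$ or $F=E_t$ for some $t\geq0$.
\end{teo}

Passing to complements gives the corresponding statement for solutions contained in $K$.
No strict stability or strict minimality is required of $K$.

In the classical case, Hardt and Simon \cite{HS} prove this for \emph{minimizers} $F$. There the equation
alone is not enough: the union of two leaves is a counterexample, and so is the catenoid in $\R^4$, which lies
in a half-space. When $K$ is a half-space, Theorem \ref{rig_teo} reduces to a half-space theorem,
and we make no claim of novelty for that case.

An orthogonal map preserving $K$ sends a leaf to a leaf on the same side and at the same distance from the
origin, hence to itself. Together with \cite{DW}, this gives the following.

\begin{coroll}
For every $s\in(0,1)$, each side of the Simons cone in $\R^8$ contains exactly one nonempty
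solution other than the cone, up to dilations. This solution is a smooth, $O(4)\times O(4)$-invariant entire minimizer.
\end{coroll}

\subsection{Sharp stability}

We measure the size of a set $A$, as seen from the ball $B_r(x)$, by the scale invariant quantity
\[
\|A\|_{x,r}:=r^s\int_A\frac{dy}{(r+|y-x|)^{n+s}}.
\]

\begin{teo}\label{stab_teo}
Let $E$ be $s$-minimal in an open set $\Omega$, let $x\in\partial E$ and let $B_r(x)\subset\Omega$.
Then, for every $F$ with $F\setminus\Omega=E\setminus\Omega$,
\[
\|E\Delta F\|_{x,r}\leq C\Big(\frac{P_s(F,\Omega)-P_s(E,\Omega)}{r^{n-s}}\Big)^{1/2}
+C\,\frac{|(E\Delta F)\cap B_r(x)|}{r^n},
\]
where $C=C(n,s)$.
\end{teo}

Thus a competitor with small excess that is close to $E$ in one ball is close to $E$ in all of $\Omega$.
This is a nonlocal effect, since two classical minimizers with the same datum may share one component
and differ elsewhere.

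\begin{coroll}\label{stab_cor}
There exist $\Lambda>1$ and $c>0$, depending only on $n$ and $s$, with the following property.
If $x\in\partial E$ and $E$ is $s$-minimal in $B_{\Lambda R}(x)$, then
\begin{equation}\label{quad}
P_s(F,B_R(x))-P_s(E,B_R(x))\geq c\,R^{-n-s}\,|E\Delta F|^2\qquad\text{whenever }E\Delta F\subset B_R(x).
\end{equation}
\end{coroll}

For each such $E$ the exponent $2$ cannot be lowered, by Lemma \ref{layer_lem}.
For the Simons cone, \eqref{quad} is proved by calibration in \cite[Theorem 1.1]{DW}, with a constant
independent of $s$. For the classical perimeter, inequalities of this type were obtained by De Philippis
and Maggi \cite{DM} for smooth minimizers and for Lawson cones. We know of no classical version
for arbitrary singular minimizers.

\subsection{Notation and assumptions}

\begin{itemize}
\item The letters $c,C$ denote positive constants depending on $n$ and $s$. In Sections \ref{comp_sec} and
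\ref{rig_sec} they may also depend on the cone and its foliation.
\item We write $\|A\|_r:=\|A\|_{0,r}$, $\|A\|:=\|A\|_1$ and $I_y(A):=\int_A|z-y|^{-n-s}dz$.
Notice that $\|A\|_r=\|r^{-1}A\|\leq C$.
\item $N_t(S)$ is the open $t$-neighborhood of $S$.
\item Minimizers are identified up to null sets, and we use the representative made of the points
having a neighborhood contained in the set up to a null set. By (T1) below, an entire minimizer $E$ is then
the interior of $\overline E$, and $|\partial E|=0$.
\end{itemize}

\section{Tools}

\subsection{Known results}

Let $E$ be $s$-minimal in $\Omega$ and let $x\in\partial E\cap\Omega$. We use the following facts.

\begin{itemize}
\item[(T1)] If $B_r(x)\subset\Omega$, then each of $E\cap B_r(x)$ and $E^c\cap B_r(x)$ contains a ball of radius
$c_0r$, where $c_0=c_0(n,s)>0$ (\cite[Section 4]{CRS}).
\item[(T2)] If $B_{2r}(x)\subset\Omega$, the classical perimeter of $E$ in $B_r(x)$ is at most $Cr^{n-1}$ (\cite{CSV}).
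\item[(T3)] If $E$ has a tangent ball at $x$, or if $\partial E$ is a Lipschitz graph near $x$, then $\partial E$ is
$C^\infty$ near $x$ and $H_s[E](x)=0$. If $s$-minimal sets converge to $E$ in $L^1_{loc}$, their boundaries
converge as $C^2$ graphs near every smooth point of $\partial E\cap\Omega$ (\cite[Section 6]{CRS}, \cite{BFV}, \cite{FV}).
\item[(T4)] If $F\supset E$ is $s$-minimal in $\Omega$ and $x\in\partial F$, then $F=E$ (\cite{DSV}).
\item[(T5)] A sequence of sets with locally bounded $s$-perimeters has a subsequence converging in $L^1_{loc}$,
$P_s$ is lower semicontinuous, and limits of entire minimizers are entire minimizers (\cite{CRS,Lom}).
\end{itemize}

We also use three elementary facts. First, $P_s(F,\Omega)-P_s(G,\Omega)$ does not change if $\Omega$ is
replaced by a smaller open set containing $F\Delta G$. Second, if $F\Delta G\subset\Omega$, then
\begin{equation}\label{submod}
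P_s(F\cup G,\Omega)+P_s(F\cap G,\Omega)+2\Ll_s(F\setminus G,G\setminus F)=P_s(F,\Omega)+P_s(G,\Omega).
\end{equation}
For arbitrary $F$ and $G$ the inequality ``$\leq$'' holds once the term $\Ll_s$ is dropped.
Third, if $H_s[D](y)$ is finite and so is one of the two integrals below, then
\begin{equation}\label{Hdiff}
H_s[F](y)=H_s[D](y)+2I_y(D\setminus F)-2I_y(F\setminus D).
\end{equation}

\subsection{Two volume estimates}

\begin{lem}\label{tube_lem}
If $E$ is an entire minimizer, then $|N_t(\partial E)\cap B_r(x)|\leq Ct\,r^{n-1}$ for all $x\in\R^n$ and $t,r>0$.
\end{lem}
\begin{proof}
We may suppose that $t\leq r$. Take a maximal $t$-separated set $\{x_i\}\subset\partial E\cap B_{2r}(x)$.
The balls $B_{t/2}(x_i)$ are disjoint. By (T1) and the relative isoperimetric inequality, $E$ has classical
perimeter at least $ct^{n-1}$ in each of them. By (T2) there are at most $C(r/t)^{n-1}$ such balls.
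Since the balls $B_{2t}(x_i)$ cover $N_t(\partial E)\cap B_r(x)$, the claim follows.
\end{proof}

Density estimates without minimality have been studied before (see \cite{Tho} for the surface measure).
We include a proof of the version that we need.

\begin{lem}\label{dens_lem}
If $G$ is a solution and $x\in\overline G$, then $|G\cap B_r(x)|\geq cr^n$ for every $r>0$.
\end{lem}
\begin{proof}
Let $z\notin\overline G$, let $d=d(z):=\operatorname{dist}(z,G)$ and let $y\in\partial G\cap\partial B_d(z)$.
We have $H_s[G](y)\leq0$. Hence \eqref{Hdiff}, with $D=B_d(z)^c$, gives $I_y(G^c\setminus B_d(z))\leq Cd^{-s}$.
For $\theta\in(0,1)$ it follows that
\[
|(G^c\setminus B_d(z))\cap B_{\theta d}(y)|\leq C\theta^s|B_{\theta d}|.
\]
At least half of $B_{\theta d}(y)$ lies outside $B_d(z)$. Fixing $\theta$ small, we get $|G\cap B_{2d}(z)|\geq cd^n$.

For $z\in B_{r/3}(x)\setminus\overline G$ the balls $B_{2d(z)}(z)$ lie in $B_r(x)$. Vitali's covering lemma gives
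$|B_{r/3}(x)\setminus\overline G|\leq C|G\cap B_r(x)|$. Since $|\partial G|=0$, this proves the claim.
\end{proof}

\section{Stability and separation}

\subsection{Proof of Theorem \ref{stab_teo} and Corollary \ref{stab_cor}}

The first step is to add volume to $E$ at a quadratic cost. We use the localized translations of Savin and
Valdinoci \cite{SV}.

\begin{lem}\label{layer_lem}
There exist $t_1,c_1,C_1>0$, depending only on $n$ and $s$, with the following property.
If $E$ is $s$-minimal in $B_1$ and $0\in\partial E$, then for every $t\in[0,t_1]$ there is a set $E^t$ with
\[
E^t\Delta E\subset B_1,\qquad|E^t\setminus E|\geq c_1t,\qquad P_s(E^t,B_1)-P_s(E,B_1)\leq C_1t^2.
\]
\end{lem}
\begin{proof}
By (T1) there are balls $B_\rho(a)\subset E\cap B_{1/2}$ and $B_\rho(b)\subset E^c\cap B_{1/2}$, with $\rho=c_0/2$.
Let $e:=(b-a)/|b-a|$, fix $\zeta\in C_c^\infty(B_1)$ with $\zeta=1$ in $B_{3/4}$, and set
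\[
\Psi_t(x):=x+t\zeta(x)e,\qquad E^t:=\Psi_t(E).
\]
For small $|t|$, the map $\Psi_t$ is a diffeomorphism and $E^t=E+te$ in $B_{1/2}$.
Let $0<t<\rho/2$ and $z\perp e$ with $|z|<\rho/2$. The integral of $\chi_{E^t}-\chi_E$ on the segment from $a+z$
to $b+z$ equals $t$. Integrating in $z$, we get $|E^t\setminus E|\geq c_1t$.

After a change of variables, $P_s(E^t,B_1)$ is the integral defining $P_s(E,B_1)$ with the extra factor
\[
\omega_t(x,y):=\det D\Psi_t(x)\,\det D\Psi_t(y)\Big(\frac{|x-y|}{|\Psi_t(x)-\Psi_t(y)|}\Big)^{n+s}.
\]
Since $\omega_0=1$ and $|\partial_t^2\omega_t|\leq C$, we obtain
\[
P_s(E^t,B_1)+P_s(E^{-t},B_1)-2P_s(E,B_1)\leq Ct^2P_s(E,B_1).
\]
By minimality, $P_s(E^{-t},B_1)\geq P_s(E,B_1)$ and $P_s(E,B_1)\leq P_s(E\setminus B_1,B_1)\leq C$.
This gives the last estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab_teo}]
We may suppose that $x=0$, $r=1$ and $P_s(F,\Omega)<\infty$. Let
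\[
\D:=P_s(F,\Omega)-P_s(E,\Omega),\qquad m:=|(E\Delta F)\cap B_1|,\qquad\mu:=\|(F\setminus E)\setminus B_1\|.
\]
Both $F\cup E^t$ and $F\cap E^t$ are competitors for $E$. Therefore \eqref{submod} and Lemma \ref{layer_lem} give
\[
2\Ll_s(F\setminus E^t,E^t\setminus F)\leq\D+C_1t^2.
\]
The set $F\setminus E^t$ contains $(F\setminus E)\setminus B_1$, while $|(E^t\setminus F)\cap B_1|\geq c_1t-m$.
Since $|y-z|\leq1+|y|$ for $z\in B_1$, we find
\[
2\mu\,(c_1t-m)\leq\D+C_1t^2\qquad\text{for all }t\in[0,t_1].
\]
Recall that $\mu\leq C$. Thus we can take $t=\kappa\mu$ with $\kappa=\kappa(n,s)\leq c_1/C_1$ small, and we get
$c_1\kappa\mu^2\leq\D+2m\mu$. Hence $\mu\leq C(\D^{1/2}+m)$.

The same argument for $E^c$ and $F^c$ bounds $\|(E\setminus F)\setminus B_1\|$.
Finally, $\|(E\Delta F)\cap B_1\|\leq m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{stab_cor}]
Let $x=0$ and $R=1$, and fix $\Lambda$ with $c_0(\Lambda-1)>2$. By (T1), the connected set
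$B_{\Lambda-1}\setminus\overline{B_2}$ meets both $E$ and $E^c$, so it contains a point $x_0\in\partial E$.
We have $B_1(x_0)\subset B_\Lambda\setminus B_1$ and $\|E\Delta F\|_{x_0,1}\geq(1+\Lambda)^{-n-s}|E\Delta F|$.
The claim follows from Theorem \ref{stab_teo}, applied in $\Omega=B_\Lambda$ at the point $x_0$.
\end{proof}

\subsection{A linear separation estimate}

The next result can be seen as a nonlinear version of the weak Harnack inequality on nonlocal minimal
surfaces of Cabr\'e and Cozzi \cite{CC}. Ordered families of minimizers are also studied in \cite{DFV}.
The point of the proof is to compare $F$ with a \emph{similar copy} of $E$. This copy is again a minimizer,
so that the curvature of $\partial E$ never enters the estimate.

\begin{prop}\label{sep_prop}
Let $E$ be an entire minimizer and let $F\supset E$ be a solution. If $\overline E\cap\overline{B_{2r}(x)}\subset F$, then
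\[
\operatorname{dist}\big(E\cap B_r(x),F^c\big)\geq c\,r\,\|F\setminus E\|_{x,r}.
\]
\end{prop}
\begin{proof}
We may suppose that $x=0$, $r=1$, $E\cap B_1\neq\emptyset$ and $F\neq\R^n$.
Fix $\eta\in C_c^\infty(B_2)$ with $0\leq\eta\leq1$, $\eta=1$ in $B_1$ and $|\nabla\eta|^2\leq C\eta$. Let
\[
\delta:=\inf\big\{\operatorname{dist}(z,F^c)/\eta(z)\ \big|\ z\in\overline E,\ \eta(z)>0\big\}.
\]
By assumption $\delta>0$, and the infimum is attained at a point $x_0$.
It is enough to prove that $\|F\setminus E\|\leq C\delta$. In doing so we may assume that
$4\delta\max\{1,\sup|\nabla\eta|\}\leq1$.

Let $\eta_0:=\eta(x_0)$, $q:=\nabla\eta(x_0)$, and let $y_0=x_0+\delta\eta_0e\in F^c$, with $|e|=1$.
The ball $B_{\delta\eta_0}(x_0)\subset F$ is tangent to $\partial F$ at $y_0$, hence $H_s[F](y_0)\geq0$.
The function $|z-y_0|-\delta\eta(z)$ is nonnegative on $\overline E$ and vanishes at $x_0$, where its gradient is
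$-e-\delta q\neq0$. Thus $x_0\in\partial E$, the set $E$ has an exterior tangent ball there, and $H_s[E](x_0)=0$ by (T3).

\emph{Step 1: the similarity.}
Let $v:=e+\delta q$. Let $\mathcal R$ be the rotation of a plane containing $e$ and $v$ that takes $v/|v|$ to $e$,
extended by the identity, and let $M:=|v|\mathcal R-\mathrm{Id}$. Then $M^Te=\delta q$.
Moreover $|M|\leq|v-e|=\delta|q|$, as one sees by regarding $|v|\mathcal R$ as a complex multiplication in that plane.
Define
\[
\Phi(z):=y_0+(\mathrm{Id}+M)(z-x_0).
\]
With $\xi:=z-x_0$, we have
\[
|\Phi(z)-z|^2=|\delta\eta_0e+M\xi|^2\leq\delta^2\big(\eta_0^2+2\eta_0\,q\cdot\xi+|q|^2|\xi|^2\big).
\]
Using $\sqrt a\leq(a+\eta_0^2)/(2\eta_0)$, the bound $|q|^2\leq C\eta_0$ and Taylor's formula, we get
$|\Phi(z)-z|\leq\delta\eta(z)+C\delta|\xi|^2$. We also have $|\Phi(z)-z|\leq C\delta(1+|\xi|)$. Therefore
\begin{equation}\label{phi_est}
|\Phi(z)-z|\leq\delta\eta(z)+\delta\omega(z),\qquad\text{where }\omega(z):=C\min\{|\xi|^2,|\xi|\}.
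\end{equation}

\emph{Step 2: the set $\Phi(E)\setminus F$ is thin.}
Suppose that $z\in E$ and $\operatorname{dist}(z,\partial E)>2\delta\omega(z)$. We claim that $\Phi(z)\in F$.
This is clear if $|\Phi(z)-z|\leq2\delta\omega(z)$. Otherwise let $z'\in E$ be the point of the segment from $z$ to
$\Phi(z)$ at distance $2\delta\omega(z)$ from $z$. By \eqref{phi_est} and the smallness of $\delta$,
\[
|\Phi(z)-z'|\leq\delta\eta(z)-\delta\omega(z)<\delta\eta(z')\leq\operatorname{dist}(z',F^c),
\]
which proves the claim. We now change variables and apply Lemma \ref{tube_lem} in the dyadic annuli centered at $x_0$:
\[
I_{y_0}(\Phi(E)\setminus F)\leq C\,I_{x_0}\big(\{\operatorname{dist}(\cdot,\partial E)\leq2\delta\omega\}\big)
\leq C\delta\sum_{j\in\mathbb Z}\frac{\min\{4^j,2^j\}}{2^{j(1+s)}}\leq C\delta.
\]

\emph{Step 3: conclusion.}
Since $\Phi$ is a similarity, $H_s[\Phi(E)](y_0)=0\leq H_s[F](y_0)$. By \eqref{Hdiff},
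\[
c\,\|F\setminus\Phi(E)\|\leq I_{y_0}(F\setminus\Phi(E))\leq I_{y_0}(\Phi(E)\setminus F)\leq C\delta.
\]
Every $w\in\Phi(E)\setminus E$ satisfies $\operatorname{dist}(w,\partial E)\leq C\delta(1+|w|)$.
Hence $\|\Phi(E)\setminus E\|\leq C\delta$, again by Lemma \ref{tube_lem}.
Adding the two estimates, we obtain $\|F\setminus E\|\leq C\delta$.
\end{proof}

\section{Existence and uniqueness of the foliation}

\subsection{Proof of Theorem \ref{fol_teo}}

\begin{lem}\label{leaf_lem}
Let $K$ be an $s$-minimal cone. There exists an entire minimizer $E\neq K,\R^n$ such that
$K\subset E\subset\lambda E$ for every $\lambda>1$.
\end{lem}
\begin{proof}
For $\tau\in(0,1)$ and $R>0$ let
\[
J_R(G):=P_s(G,B_R)-\tau\int_{G\cap B_R}|x|^{-s}dx.
\]
By the direct method, $J_1$ has a minimizer $F=F_\tau$ among the sets that coincide with $K$ outside $B_1$.

\emph{Step 1: $K\subset F$, $F\neq K$, and $F_\tau\to K$ as $\tau\to0$.}
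By \eqref{submod} and the minimality of $F$, we have $J_1(F\cap K)\leq J_1(K)$.
Since $P_s(F\cap K,B_1)\geq P_s(K,B_1)$, this forces $|K\setminus F|=0$.

Next, let $K^t$ be given by Lemma \ref{layer_lem}. By \eqref{submod} and the minimality of $K$,
we have $P_s(K\cup K^t,B_1)\leq P_s(K^t,B_1)$. Therefore
\[
J_1(K\cup K^t)\leq J_1(K)+C_1t^2-\tau c_1t<J_1(K)
\]
for small $t>0$, and $F\neq K$. Finally $P_s(F,B_1)-P_s(K,B_1)\leq C\tau$, so that $|F\Delta K|^2\leq C\tau$ by
Corollary \ref{stab_cor}.

\emph{Step 2: $F\subset\lambda F$ for $\lambda>1$.}
Both terms of $J_R$ are homogeneous of degree $n-s$. Thus $\lambda F$ minimizes $J_\lambda$ among the sets that
coincide with $K$ outside $B_\lambda$, and $J_\lambda(F\cup\lambda F)\geq J_\lambda(\lambda F)$.
The set $F\cap\lambda F$ coincides with $K$ outside $B_1$, so $J_\lambda(F\cap\lambda F)\geq J_\lambda(F)$.
By \eqref{submod} we conclude that
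\[
\Ll_s(F\setminus\lambda F,\lambda F\setminus F)=0.
\]
Since $|\lambda F\setminus K|=\lambda^n|F\setminus K|>|F\setminus K|$, the set $\lambda F\setminus F$ is not null.
Hence $F\setminus\lambda F$ is null.

\emph{Step 3: $F$ contains a ball centered at the origin.}
Choose $r\in(0,1)$ with $|(F\setminus K)\setminus B_r|>0$. Let $G$ be $s$-minimal in $B_r$, with
$G\setminus B_r=F\setminus B_r$. Since $P_s(G\cap K,B_r)\geq P_s(K,B_r)$, the set $G\cup K$ is also $s$-minimal
in $B_r$, by \eqref{submod}. The minimality of $F$ for $J_1$ gives $P_s(G\cup F,B_r)\geq P_s(F,B_r)$.
So, in the same way, $G':=(G\cup K)\cap F$ is $s$-minimal in $B_r$.
Now $K\subset G'$, $G'\neq K$ and $0\in\partial K$. By (T4), the origin is an interior point of $G'\subset F$.

\emph{Step 4: blow-up.}
Fix $\theta$ with $|K\cap B_1|/|B_1|<\theta<1$. By Steps 1 and 3, for small $\tau$ there is a smallest radius
$r_\tau>0$ such that $|F_\tau\cap B_{r_\tau}|=\theta|B_{r_\tau}|$, and $r_\tau\to0$ as $\tau\to0$.
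The set $G_\tau:=r_\tau^{-1}F_\tau$ minimizes $J_{1/r_\tau}$ with respect to its own exterior datum.
In particular $P_s(G_\tau,B_R)\leq CR^{n-s}$ for $R<1/r_\tau$, and a subsequence converges to a set $E$.

Let $G\setminus B_R=E\setminus B_R$. Comparing $G_\tau$ with $(G\cap B_R)\cup(G_\tau\setminus B_R)$, we get
\[
P_s(G_\tau,B_R)\leq P_s(G,B_R)+\Ll_s\big(B_R,(G_\tau\Delta E)\setminus B_R\big)+C\tau R^{n-s}.
\]
The middle term tends to zero by dominated convergence, since $\Ll_s(B_R,B_R^c)<\infty$.
Hence $E$ is an entire minimizer. The inclusions of Steps 1 and 2 pass to the limit, and
$|E\cap B_1|=\theta|B_1|$ shows that $E\neq K,\R^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fol_teo}]
Let $E$ be as in Lemma \ref{leaf_lem}. By (T4) we have $\overline K\subset E$, and in particular $0\in E$.
Consequently $E\neq\lambda E$ for $\lambda>1$, since otherwise $E=\R^n$. Again by (T4), $\overline E\subset\lambda E$.

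As $t\searrow0$, the sets $tE$ decrease to an $s$-minimal cone containing $K$.
Both cones have the origin on their boundary, so they coincide by (T4).
Together with (T1), this gives $\bigcap_{t>0}tE=\overline K$. It follows that
\[
p_+(x):=\inf\{t>0\ |\ x\in tE\}
\]
satisfies $\{p_+<t\}=tE$ and $\{p_+\leq t\}=t\overline E$ for $t>0$, and $\{p_+=0\}=\overline K$.
Thus $p_+$ is continuous and homogeneous of degree one.

We now prove that $p_+$ is smooth where it is positive. Let $S$ be a closed spherical cap on which $p_+>0$,
and let $\lambda\in(1,2]$. The part of $\lambda E\setminus E$ lying in the cone over $S$ is contained in a fixed
ball, and its volume is $\frac{\lambda^n-1}{n}\int_Sp_+^{-n}$. Hence, by Proposition \ref{sep_prop}, for each $R>0$
there is $c_R>0$ independent of $\lambda$ such that
\[
\operatorname{dist}\big(E\cap B_R,(\lambda E)^c\big)\geq c_R(\lambda-1).
\]
In other words, if $p_+(x)=1$, $|x|<R$ and $|y-x|<c_R$, then
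\[
p_+(y)\leq p_+(x)+c_R^{-1}|y-x|.
\]
By homogeneity, $p_+$ is locally Lipschitz in $\{p_+>0\}$.

Let $x_0\in\partial E$. For almost every $x$ near $x_0$, Euler's identity gives
\[
x_0\cdot\nabla p_+(x)=p_+(x)+(x_0-x)\cdot\nabla p_+(x)\geq\tfrac12.
\]
So $\partial E$ is a Lipschitz graph in the direction $x_0$ near $x_0$, and it is smooth by (T3).
It is also transversal to the rays, so that $p_+$ is smooth in $\{p_+>0\}$.

Let $p_-$ be the function obtained in the same way from the cone $\R^n\setminus\overline K$.
Then $p:=p_+-p_-$ has the required properties.
\end{proof}

\subsection{Comparison with the leaves}\label{comp_sec}

From now on $\partial K\setminus\{0\}$ is smooth, and $\A:=\overline{B_2}\setminus B_1$.
By (T3) there exist $t_*>0$ and $\rho\in(0,1/8)$ with the following property.
Let $0\leq t\leq t_*$ and let $x_*\in\partial E_t$, with $1/2\leq|x_*|\leq3$. In coordinates centered at $x_*$
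in which $e_n$ is the outer normal, and with $Q_r:=\{|y'|<r,\ |y_n|<r\}$, we have
\begin{equation}\label{chart}
E_t\cap Q_{2\rho}=\{y_n<\varphi(y')\}\cap Q_{2\rho},\qquad\varphi(0)=0,\quad|\nabla\varphi|\leq\tfrac14,\quad|D^2\varphi|\leq C.
\end{equation}

We need a converse of Proposition \ref{sep_prop} in the annulus $\A$. Its proof adapts the weighted maximum
argument that Caffarelli and Silvestre \cite{CS} use for the Harnack inequality.

\begin{lem}\label{sup_lem}
Let $0\leq t\leq t_*$ and let $G\supset E_t$ be a solution. Then
\[
\operatorname{dist}(x,E_t)\leq C\|G\setminus E_t\|\qquad\text{for every }x\in\overline G\cap\A.
\]
\end{lem}
\begin{proof}
Let $m:=\|G\setminus E_t\|$, so that $|(G\setminus E_t)\cap B_5|\leq Cm$.
We may suppose that $m$ is small and that $x\notin\overline{E_t}$. By Lemma \ref{dens_lem},
$\operatorname{dist}(x,E_t)\leq Cm^{1/n}$. Hence we can use the coordinates \eqref{chart} at a point $x_*\in\partial E_t$
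nearest to $x$. In these coordinates $x=(0,\operatorname{dist}(x,E_t))$.

A point $y\in\overline G\cap\overline{Q_\rho}$ at height $h=y_n-\varphi(y')>0$ has distance at least $h/2$ from $E_t$.
Lemma \ref{dens_lem} then gives
\begin{equation}\label{rough}
h^n\leq Cm,
\end{equation}
and in particular $h\leq\rho/4$. Define
\[
M:=\max\Big\{\big(y_n-\varphi(y')\big)\big(\tfrac{\rho^2}4-|y'|^2\big)^n\ \Big|\ y\in\overline G\cap\overline{Q_\rho},\ |y'|\leq\tfrac\rho2\Big\}>0.
\]
It is enough to show that $M\leq Cm$. Let $y_0$ be a maximum point, let $h$ be its height and let
$d:=\rho/2-|y_0'|$, so that $M\leq Chd^n$. Let $\theta>0$ be a small constant, to be fixed below.
If $h\geq\theta d$, then \eqref{rough} gives $M\leq Cd^n\leq C\theta^{-n}m$. We can thus suppose that $h<\theta d$.

The function $\psi(y'):=M(\rho^2/4-|y'|^2)^{-n}$ satisfies $\psi(y_0')=h$ and
\[
ch\leq\psi\leq Ch,\qquad|\nabla\psi|\leq Ch/d,\qquad|D^2\psi|\leq Ch/d^2\qquad\text{for }|y'-y_0'|\leq d/2.
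\]
Let $Z:=\{|y'-y_0'|<d/2,\ |y_n|<\rho\}$ and $D:=E_t+he_n$. Let $W$ be the set that coincides with
$\{y_n<\varphi+\psi\}$ in $Z$ and with $D$ outside $Z$. Then $G\cap Z\subset W$, and $W$ touches $G$ from outside at $y_0$.
So $H_s[G](y_0)\leq0$, and \eqref{Hdiff} gives
\begin{equation}\label{three}
2I_{y_0}(W\setminus G)\leq|H_s[W](y_0)|+2I_{y_0}(G\setminus W).
\end{equation}
We estimate the three terms in turn.

Let $\Theta(a):=\int_0^a(1+\sigma^2)^{-(n+s)/2}d\sigma$, and for $z\in\R^{n-1}$ let
\[
a(z):=\frac{\varphi(y_0'+z)-\varphi(y_0')}{|z|},\qquad b(z):=\frac{\psi(y_0'+z)-\psi(y_0')}{|z|}.
\]
Since $H_s[D](y_0)=0$, an integration in the vertical variable gives
\[
H_s[W](y_0)=-2\,\mathrm{p.v.}\int_{|z|<d/2}\frac{\Theta(a+b)-\Theta(a)}{|z|^{n-1+s}}\,dz.
\]
The function $\Theta'$ is even, bounded and Lipschitz. Hence the sum of the numerators at $z$ and $-z$ is bounded
in absolute value by
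\[
C(1+|b(z)|)\,|b(z)+b(-z)|+C|b(z)|\,|a(z)+a(-z)|\leq Ch\,d^{-2}|z|.
\]
Therefore $|H_s[W](y_0)|\leq Chd^{-1-s}$.

The set $G\setminus W$ lies outside $Z\supset B_{d/2}(y_0)$, and it is contained in $(G\setminus E_t)\cup(E_t\setminus D)$.
Moreover $E_t\setminus D\subset N_{2h}(\partial E_t)\setminus Q_\rho$. By Lemma \ref{tube_lem},
\[
I_{y_0}(G\setminus W)\leq Cd^{-n-s}m+Ch.
\]

Finally, the set $\{|y'-y_0'|<\theta d,\ \varphi<y_n<\varphi+\psi\}$ is contained in $(W\setminus E_t)\cap B_{C\theta d}(y_0)$,
and it has volume at least $ch(\theta d)^{n-1}$. Its intersection with $G$ has volume at most $Cm$. Thus
\[
I_{y_0}(W\setminus G)\geq c\,h(\theta d)^{-1-s}-C(\theta d)^{-n-s}m.
\]

None of these constants depends on $\theta$. Inserting the three estimates in \eqref{three} and fixing $\theta$
small, we get $hd^{n-1}\leq Cm$. Hence $M\leq Cm$.
\end{proof}

The next lemma records what happens when a leaf touches a solution.

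\begin{lem}\label{touch_lem}
Let $F$ be a solution and let $D$ be a translate of one of the sets $E_t$. Let $x\in\partial D\cap\partial F$ be a point
at which $\partial D$ is smooth, and let $C_0:=3^{n+s}$.
\begin{enumerate}
\item[(i)] If $D\subset F$, then $D=F$.
\item[(ii)] If $x\in B_1$ and $D\cap B_2\subset F$, then $\|F\setminus D\|\leq C_0\|D\setminus F\|$.
\item[(iii)] If $x\in B_1$ and $F\cap B_2\subset\overline D$, then $\|D\setminus F\|\leq C_0\|F\setminus D\|$.
\end{enumerate}
\end{lem}
\begin{proof}
In cases (i) and (ii) we have $H_s[F](x)\geq0=H_s[D](x)$. So $I_x(F\setminus D)\leq I_x(D\setminus F)$, by \eqref{Hdiff}.
In case (i) the open set $F\setminus\overline D$ is then empty, and $F=D$.
In case (ii) we use that $|y-x|\leq1+|y|$ for all $y$, while $|y-x|\geq(1+|y|)/3$ for $|y|\geq2$.
Case (iii) is symmetric.
\end{proof}

\begin{lem}\label{vertex_lem}
If $F\supset K$ is a solution and $F\neq K$, then $0\in F$.
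\end{lem}
\begin{proof}
Suppose that $0\notin F$. We have $p\geq0$ on $F^c$, and $p>0$ on the compact set $\A\setminus F$ by
Lemma \ref{touch_lem}(i). For small $h\in K$, let $t_h$ be the minimum of $p(\cdot-h)$ on
$\overline{B_2}\setminus F$, attained at $x_h$. Then $t_h\to0$ as $h\to0$, and $x_h\in B_1$ for small $h$.

Since $h\in F$, we have $x_h\neq h$. So the boundary of $D_h:=E_{t_h}+h$ is smooth at $x_h$, and
Lemma \ref{touch_lem}(ii) gives $\|F\setminus D_h\|\leq C_0\|D_h\setminus F\|$.
Letting $h\to0$ we get $\|F\setminus K\|=0$. Hence $F=K$, which is a contradiction.
\end{proof}

We can now turn an inequality between volumes into an inclusion.

\begin{prop}\label{comp_prop}
There exists $L>1$ with the following property. Let $0\leq t<t'$, let $R>0$ with $t\leq t_*R$, and let
$F\supset E_t$ be a solution with $F\neq E_t$.
\begin{enumerate}
\item[(a)] If $\|F\setminus E_t\|_R\geq L\|E_{t'}\setminus E_t\|_R$, then $E_{t'}\cap B_R\subset F$.
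\item[(b)] If $\|E_{t'}\setminus E_t\|_R\geq L\|F\setminus E_t\|_R$, then $F\cap B_R\subset\overline{E_{t'}}$.
\end{enumerate}
\end{prop}
\begin{proof}
By scaling we may take $R=1$. Let $(G_1,G_2)$ be the pair $(E_{t'},F)$ in case (a) and the pair $(F,E_{t'})$ in case (b).
Setting $m_i:=\|G_i\setminus E_t\|$, we have $m_2\geq Lm_1>0$.

By Lemma \ref{touch_lem}(i), $\overline{E_t}\setminus\{0\}\subset G_2$. Thus Proposition \ref{sep_prop} applies in
$B_{1/4}(y)$ for every $y\in\A$, and it shows that $N_{cm_2}(E_t)\cap\A\subset G_2$.
Together with Lemma \ref{sup_lem}, this gives
\begin{equation}\label{ordered}
\overline{G_1}\cap\A\subset G_2,
\end{equation}
provided $L$ is large. We also require that $L>1+C_0$.

Suppose that (a) fails. Then the minimum $\sigma$ of $p$ on $\overline{B_2}\setminus F$ lies in $[t,t')$.
By \eqref{ordered} it is attained at a point $x\in B_1$. If $\sigma=0$, then $t=0$ and $x\neq0$ by Lemma \ref{vertex_lem}.
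So in every case $\partial E_\sigma$ is smooth at $x$, and Lemma \ref{touch_lem}(ii) yields
\[
m_2-m_1\leq\|F\setminus E_\sigma\|\leq C_0\|E_\sigma\setminus F\|\leq C_0m_1.
\]
This contradicts the choice of $L$.

Suppose that (b) fails. Then the maximum $\sigma$ of $p$ on $\overline F\cap\overline{B_2}$ is larger than $t'$.
By \eqref{ordered} it is attained in $B_1$. Lemma \ref{touch_lem}(iii) yields
\[
m_2-m_1\leq\|E_\sigma\setminus F\|\leq C_0\|F\setminus E_\sigma\|\leq C_0m_1,
\]
and we reach the same contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{rig_teo}}\label{rig_sec}

\begin{lem}\label{ratio_lem}
Let $0\leq t<t''$. There exist $t'\in(t,t'')$ and a sequence $R_j\to\infty$ such that
\[
\|E_{t''}\setminus E_t\|_{R_j}\geq L^2\|E_{t'}\setminus E_t\|_{R_j}.
\]
\end{lem}
\begin{proof}
Suppose first that $t>0$. For $N\geq2$, let $\lambda:=(t''/t)^{1/N}$ and $t':=\lambda t$.
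The set $E_{t''}\setminus E_t$ is the disjoint union of the sets $\lambda^k(E_{t'}\setminus E_t)$, for $0\leq k<N$.
For $\mu\geq1$ we have $\|\mu A\|_R=\|A\|_{R/\mu}\geq\mu^{-s}\|A\|_R$. Hence
\[
\|E_{t''}\setminus E_t\|_R\geq N(t/t'')^s\,\|E_{t'}\setminus E_t\|_R\qquad\text{for every }R>0,
\]
and it suffices to take $N$ large.

Now let $t=0$ and set $\Gamma(\sigma):=\|E_\sigma\setminus K\|$, so that $\|E_\sigma\setminus K\|_R=\Gamma(\sigma/R)$.
Since $0\in\partial K$, Proposition \ref{sep_prop} gives
\[
0<\Gamma(\sigma)\leq C\operatorname{dist}(0,E_\sigma^c)\leq C\sigma\qquad\text{for }\sigma>0.
\]
Let $\eps:=1/(2L^2)$. If we had $\Gamma(\eps\sigma)>L^{-2}\Gamma(\sigma)$ for all $\sigma\leq\sigma_0$, then
$L^{-2k}\Gamma(\sigma_0)\leq C\eps^k\sigma_0$ for all $k$, which is impossible.
So there is a sequence $\sigma_j\to0$ with $\Gamma(\sigma_j)\geq L^2\Gamma(\eps\sigma_j)$.
We take $t':=\eps t''$ and $R_j:=t''/\sigma_j$.
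\end{proof}

\begin{proof}[Proof of Theorem \ref{rig_teo}]
Let $t:=\sup\{\sigma\geq0\ |\ E_\sigma\subset F\}$. If $t=\infty$, then $F=\R^n$.
Otherwise $E_t\subset F$, and we suppose by contradiction that $F\neq E_t$.

Fix $t''>t$, and let $t'$ and $R_j$ be as in Lemma \ref{ratio_lem}. Since $E_{t'}\not\subset F$,
Proposition \ref{comp_prop}(a) shows that, for all large $j$,
\[
\|F\setminus E_t\|_{R_j}<L\|E_{t'}\setminus E_t\|_{R_j}\leq L^{-1}\|E_{t''}\setminus E_t\|_{R_j}.
\]
By Proposition \ref{comp_prop}(b), $F\cap B_{R_j}\subset\overline{E_{t''}}$.
Letting $j\to\infty$ and then $t''\searrow t$, we obtain $F\subset\{p\leq t\}=\overline{E_t}$.
As $F$ is open, this means that $F=E_t$, which is the desired contradiction.
\end{proof}

\end{document}
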